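\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\cal O}}
\newcommand{\JJ}{{\cal J}}
\newcommand{\BB}{{\cal B}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\begin{document}

\begin{center}
\large \bf Birational geometry of non-singular\\ Fano hypersurfaces of higher index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
Let $V$ be an arbitrary non-singular Fano hypersurface of degree $d$ and index $r$, where $d\geqslant 120r+13$. We prove that every rational fibration of $V$ whose fibres are not of general type is cut out on $V$ by a rational fibration of the ambient projective space. The dimension of its base is at most $r+8r(r+3)/(d-16r)$. If $r\geqslant 2$, $d\geqslant 16r(r+6)$ and the fibres are uniruled, then the dimension of the base is at most $r-1$, which is the bound conjectured by Pukhlikov.

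Bibliography: 22 titles.
\end{quote}\vspace{0.5cm}

\noindent 14E05, 14J45, 14J70

\section*{Introduction}

{\bf 0.1. Statement of the main result.} Throughout the paper $V=\{f=0\}$ is a non-singular hypersurface of degree $d$ in the complex projective space $\PP=\PP^{M+1}$, and
$$
K_V=-rH,\qquad r=M+2-d\geqslant 1.
$$
The letter $H$ denotes the hyperplane class and all its pull backs.

A {\it fibration} on a variety $X$ is a dominant rational map $X\dashrightarrow S$ with an irreducible general fibre, where $0<\dim S<\dim X$. Canonical classes of fibres are always taken on non-singular projective models.

The obvious way to fibre $V$ is to fibre $\PP$ and intersect the fibres with $V$. For example, linear projections give fibrations of $V$ over $\PP^{r-1}$ with Fano fibres and over $\PP^r$ with Calabi--Yau fibres. We show that there is no other way, provided that the fibres are not of general type and the index is less than a fixed fraction of the degree.

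{\bf Theorem 1.} {\it Assume that $d\geqslant 120r+13$. Let $\lambda\colon V\dashrightarrow S$ be a fibration whose general fibre is not of general type.

{\rm (i)} There is a fibration $\Lambda\colon\PP\dashrightarrow S$ with $\Lambda|_V=\lambda$, such that the general fibre of $\lambda$ is the whole intersection, with multiplicity one, of $V$ with the corresponding fibre $G$ of $\Lambda$. The class $K_G+(M+1-9r)H$ is not pseudoeffective.

{\rm (ii)} The base satisfies the inequality}
$$
\dim S\leqslant r+\frac{8r(r+3)}{d-16r}.
$$

No generality assumptions are made on $V$, and the index is allowed to grow linearly with the dimension.

Pukhlikov conjectured \cite[Conjecture 1]{Pukh16} that for $[(M+5)/2]\leqslant d\leqslant M$ every structure of a rationally connected fibre space on $V$ has a base of dimension at most $r-1$. By part (ii), the leading term of this bound is correct whenever $r/M\to 0$. In a smaller range we obtain the bound itself.

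{\bf Theorem 2.} {\it Assume that $r\geqslant 2$ and $d\geqslant 16r(r+6)$. Then every fibration $V\dashrightarrow S$ with uniruled fibres satisfies $\dim S\leqslant r-1$.}

{\bf Corollary 1.} {\it Assume that $d\geqslant 120r+13$.

{\rm (i)} The base of every Mori fibre space birational to $V$ is unirational, and its dimension is less than $r+(r+3)/13$. In particular, $V$ is not rational and is not birational to a conic bundle or a del Pezzo fibration.

{\rm (ii)} If also $d>8r(r+5)$, then the fibres of every fibration of $V$ over a base of dimension $\geqslant r+1$ are of general type.}

We do not prove the conjecture in its full range, and we do not consider its second part, which concerns the case $\dim S=r-1$.\vspace{0.3cm}

{\bf 0.2. Test systems and extremal forms.} For a divisorial valuation $u=\ord_E$ over a non-singular variety we write $A(u)$ for its log discrepancy. A {\it form of degree $m$} on $V$ is a section of $\OO_V(m)$.

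{\bf Definition 1.} A {\it test system} is a finite sum $\nu=\sum c_iu_i$ of divisorial valuations over $V$ with positive rational weights, such that
$$
\nu(\sigma)=\sum c_iu_i(\sigma)\leqslant\deg\sigma
$$
for every non-zero form $\sigma$ on $V$. Its {\it log discrepancy} is $\alpha=\sum c_iA(u_i)$. A form $\sigma$ is {\it extremal} if $\nu(\sigma)=\deg\sigma$.

A suitable family of curves covering the fibres of $\lambda$ gives a test system with $\alpha$ at most about $2r$. The forms that define $\lambda$ are extremal for it. In Subsection 2.1 we attach to every valuation $u$ over $V$ a valuation $\wt u$ over $\PP$ with $\wt u(f)=4A(u)$. Theorem 1 is derived from the following fact.

{\bf Theorem 3.} {\it Let $\nu$ be a test system with $d>60\alpha+12$. Then every extremal form $\sigma$ on $V$ is the restriction of a form $\wt\sigma$ on $\PP$ such that $\wt u_i(\wt\sigma)=u_i(\sigma)$ for all $i$.}

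There is no bound on the degree of $\sigma$ or on the number and complexity of the valuations $u_i$.\vspace{0.3cm}

{\bf 0.3. The method.} We do not exclude or untwist maximal singularities one at a time. We move all of them to $\PP$ together.

Let $m=\deg\sigma$. For $t=1,\dots,m$ we construct forms of degree $t$ on $\PP$ whose vanishing orders approximate $\frac tm u_i(\sigma)$, with a weighted error that does not depend on $t$. The passage from $t-1$ to $t$ has two parts.

The first part extracts new forms from the linear syzygies of a multiplier ideal on $V$. It halves the error along $V$, but increases the error in the direction normal to $V$.

The second part shows that the error in the normal direction actually vanishes. If it did not, $V$ would contain a subvariety with a very negative canonical class, and a non-singular hypersurface has no such subvarieties.\vspace{0.3cm}

{\bf 0.4. The structure of the paper.} In \S 1 we bound the canonical classes of subvarieties of $V$ from below. In \S 2 we lift valuations to $\PP$ and prove the vanishing of the normal error. In \S 3 we carry out the induction and obtain Theorem 3. Theorem 1 is proved in \S 4, and Theorem 2 in \S 5.

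We use without further reference the basic facts on multiplier ideals $\JJ(\cdot)$ from \cite[Chapter 9]{Laz}: the valuative description, Nadel vanishing and subadditivity.\vspace{0.3cm}

{\bf 0.5. Historical remarks.} Non-singular hypersurfaces of index one and dimension at least three are birationally superrigid; see \cite{IM,Pukh13,dF}. For index two, Pukhlikov described all structures of a rationally connected fibre space on a Zariski general hypersurface of dimension $M\geqslant 16$ \cite{Pukh16}. He then extended the description to regular hypersurfaces with quadratic singularities \cite{Pukh20}, and that paper is our starting point.

For higher index, the results on fibrations known to us concern very general hypersurfaces and use reduction to positive characteristic; see \cite{Kol95,Fia}. Non-rationality is much better understood, both by specialization \cite{Sch,Hot} and by quantum cohomology \cite{CCKKM}. We claim no novelty for that part of Corollary 1.

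Theorem 1 (i) is a birational analogue of Sommese's theorem on extending morphisms from ample divisors \cite{Som}. Lemma 1.1 is a variant of an inequality in Yu's proof of the Debarre--de Jong conjecture \cite{Yu}, which develops the approach of Landsberg and Tommasi \cite{LT}. The idea of reaching a section through a chain of multiplier ideals comes from Siu's proof of the invariance of plurigenera \cite{Siu}.


\section{Subvarieties of a non-singular hypersurface}

In Subsection 1.1 we prove a numerical inequality for the Gauss map. In Subsection 1.2 we apply it on the fibres of a Mori fibre space. In Subsection 1.3 we deduce a bound for the canonical classes of subvarieties of $V$.\vspace{0.3cm}

{\bf 1.1. The Gauss bundle.} Let $Z\subset\PP$ be an irreducible subvariety of dimension $z$. Let $\pi\colon\wt Z\to Z$ be a resolution on which the Gauss map is regular. The affine tangent spaces of $Z$ form a subbundle ${\cal T}_Z\subset\OO_{\wt Z}^{M+2}$. The quotient $\BB_Z$ is globally generated of rank $\codim(Z\subset\PP)$. Set $\Gamma_Z=\det\BB_Z$.

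The Pl\"ucker coordinates of ${\cal T}_Z$ are the maximal minors of the matrix formed by the homogeneous coordinates and their first derivatives. Hence
\begin{equation}\label{pl}
K_{\wt Z}+(z+1)H\sim\Gamma_Z+J_Z,
\end{equation}
where $J_Z$ is the effective divisor such that $\OO(K_{\wt Z}-J_Z)$ is the image of $\pi^*\Omega^z_{\PP}$.

Since $V$ is non-singular, the gradient of $f$ is a surjection $\OO^{M+2}\to\OO((d-1)H)$. If $Z\subset V$, it factors through $\BB_Z$.

{\bf Lemma 1.1.} {\it Let $T$ be a projective variety of dimension $k$ with a generically finite morphism to $\PP$. Let $\BB$ be a globally generated bundle of rank $l\leqslant k$ on $T$ that surjects onto $\OO((d-1)H)$. Then $c_1(\BB)H^{k-1}\geqslant(d-1)H^k$.}

{\bf Proof} (compare \cite[Section 3]{Yu}). Set $I_j=c_j(\BB)H^{k-j}$. Write $\BB$ as the quotient of a trivial bundle by a non-zero subbundle ${\cal T}$. On the variety of lines in ${\cal T}$ the numbers $I_j$ are the mixed intersection numbers of the nef classes $\OO(1)$ and $H$. The Khovanskii--Teissier inequalities \cite[Section 1.6]{Laz} therefore give $0\leqslant I_{j+1}\leqslant(I_1/I_0)I_j$.

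The bundle $\BB^{\vee}((d-1)H)$ has a nowhere vanishing section, so its top Chern class is zero:
$$
\sum_{j=0}^{l}(-1)^j(d-1)^{l-j}I_j=0.
$$
If $I_1<(d-1)I_0$, then grouping the terms in consecutive pairs shows that this sum is positive. Q.E.D.\vspace{0.3cm}

{\bf 1.2. Mori fibre spaces.} Let $G$ be a resolution of a subvariety of $\PP$, and let $F\subset G$ be a non-singular prime divisor or zero. Let $\beta\in[0,1)$ be rational and $c\geqslant 1$ an integer. Assume that $K_G+\beta F+cH$ is not pseudoeffective.

By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for this class ends with a $\QQ$-factorial Mori fibre space $G'\to B$. Let $n$ be the dimension of its general fibre. For a divisor $D$ on $G$ let $D'$ be its transform on $G'$. Define the number $\delta(D)$ by the condition
$$
D'\equiv\delta(D)H'\quad\mbox{over }B.
$$
The function $\delta$ is linear and non-negative on effective divisors, and
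\begin{equation}\label{mori}
\delta(K_G)+\beta\delta(F)+c<0.
\end{equation}
Let $\Bs\subset G'$ be the base locus of the transform of the system of hyperplane sections. Outside $\Bs$ the map $G'\dashrightarrow\PP$ is regular, and $H'$ is the pull back of $H$.

{\bf Lemma 1.2.} {\it We have $n\geqslant c$ and $\codim(\Bs\subset G')\geqslant c$.}

{\bf Proof.} Formula (\ref{pl}) for the image of a general fibre gives $\delta(K_G)\geqslant-(n+1)$. So $n+1>c$ by (\ref{mori}).

For general hyperplane sections $H_j$ the pair $(G,\beta F+H_1+\dots+H_c)$ is log canonical. The steps of the program are negative for it, so its transform on $G'$ is log canonical too. All $H'_j$ are $\QQ$-Cartier and contain $\Bs$. By \cite[Theorem 18.22]{Kol92}, the coefficients of the $\QQ$-Cartier boundary components through a subvariety add up to at most its codimension. Q.E.D.

We call an irreducible subvariety $Z'\subset G'$ {\it admissible} if its general point lies on a fibre that meets $\Bs$ in dimension at most $n-c$. By Lemma 1.2 this holds if $Z'$ dominates $B$. It also holds for a general member of a family that covers such a subvariety. We write $Z^\circ$ for the normalization of $Z'$.

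{\bf Lemma 1.3.} {\it Let $Z'\subset G'$ be admissible of codimension $e$, and let $D$ be a divisor on $G$.

{\rm (i)} Let $\BB$ be a globally generated bundle of rank at most $c-e-1$ on a resolution of $Z^\circ$ that maps to $\PP$. Assume that $\BB$ surjects onto $\OO((d-1)H)$. If $D'|_{Z^\circ}$ minus the direct image of $\det\BB$ is $\QQ$-effective, then $\delta(D)\geqslant d-1$.

{\rm (ii)} Assume that $Z'$ maps birationally onto a subvariety $Z\subset V$ with $\codim(Z\subset\PP)\leqslant c-e-1$. If $D'|_{Z^\circ}-K_{Z^\circ}$ is $\QQ$-effective, then}
$$
\delta(D)\geqslant d-2-\dim Z.
$$

{\bf Proof.} A general fibre of $Z^\circ$ over its image in $B$ has dimension at least $n-e$. Cut it by general very ample divisors down to an irreducible variety $T$ of dimension $c-e-1$. Then $T$ misses $\Bs$, so $H$ is free and ample on $T$.

Let $C$ be the curve cut out on $T$ by general hyperplanes. It avoids the subset of codimension $\geqslant 2$ in $Z^\circ$ over which the resolution is not an isomorphism. It has no component in any divisor fixed in advance. Lemma 1.1 for the strict transform of $T$ now gives
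$$
D'\cdot C\geqslant\det\BB\cdot C\geqslant(d-1)H\cdot C.
$$
This proves (i). For (ii), apply (i) to $\BB_Z$ and $D+(\dim Z+1)H$, using (\ref{pl}). Q.E.D.\vspace{0.3cm}

{\bf 1.3. Canonical classes of subvarieties.} Set
$$
k_0=\max\{r,\lceil M/2\rceil+1\}.
$$
Since $d\leqslant M+1$, we have
\begin{equation}\label{k0}
M+2-k_0\geqslant d/2.
\end{equation}

{\bf Proposition 1.1.} {\it For every irreducible subvariety $Z\subset V$ the class $K_{\wt Z}+k_0H$ is pseudoeffective.}

{\bf Proof.} Suppose it is not, and apply Subsection 1.2 with $G=\wt Z$, $F=0$ and $c=k_0$. By Lemma 1.2, $\dim Z\geqslant k_0$, so that $\codim(Z\subset\PP)\leqslant k_0-1$. Lemma 1.3 (ii) with $Z'=G'$ gives $\delta(K_G)\geqslant d-2-M=-r$. This contradicts (\ref{mori}). Q.E.D.

We will combine this with {\it Takayama's extension theorem} \cite[Theorem 4.5]{Tak}, which says the following. Let $E$ be a non-singular prime divisor on a non-singular projective variety $Y$. Let $D\sim_{\QQ}D_0+\Delta$ be an integral divisor, where
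\begin{itemize}
\item $D_0$ is nef and big, and $E$ is not in its augmented base locus;
\item $\Delta$ is effective and does not contain $E$, and $(E,\Delta|_E)$ is klt.
\end{itemize}
Then for every $N\geqslant 1$ all sections of $N(K_E+D|_E)$ extend to sections of $N(K_Y+E+D)$.

{\bf Proposition 1.2.} {\it In this situation assume that $D_0$ is ample and that a birational morphism $Y\to\PP$ maps $E$ onto a subvariety $Z\subset V$. If $K_E+D|_E$ has a non-zero section on the generic fibre of $E\to Z$, then $K_Y+E+D+k_0H$ is $\QQ$-effective.}

{\bf Proof.} Write $D|_E\sim_{\QQ}\Delta_E$, where $(E,\Delta_E)$ is klt and $\Delta_E$ is big. Let $p\colon E_1\to Z_1$ be a non-singular model of the Stein factorization of $E\to Z$. We may assume that $E_1$ carries a klt boundary $\Delta_1$ with normal crossings, such that $K_{E_1}+\Delta_1$ is the pull back of $K_E+\Delta_E$ plus an effective exceptional divisor.

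The class $K_{E_1}+\Delta_1$ is $\QQ$-effective on the general fibre of $p$. By the positivity of relative log canonical classes \cite{BP,CP}, this implies that $K_{E_1}+\Delta_1-p^*K_{Z_1}$ is pseudoeffective. As $Z_1$ is generically finite over $Z$, Proposition 1.1 shows that $K_{Z_1}+k_0H$ is pseudoeffective.

Therefore $K_E+\Delta_E+k_0H$ is pseudoeffective. Since the boundary is big, this class is $\QQ$-effective \cite[Theorem D]{BCHM}. Now apply Takayama's theorem to $D+k_0H$. Q.E.D.


\section{Valuations on the ambient space}

We fix a test system $\nu=\sum c_iu_i$ with $4\alpha<d$. In Subsection 2.1 we lift it to $\PP$. In Subsection 2.2 we show that if an ideal on $\PP$ is nearly extremal, then its orders can be computed after restriction to $V$.

We will often use the inequality
\begin{equation}\label{der}
u(\xi g)\geqslant u(g)-A(u),
\end{equation}
where $u$ is a divisorial valuation over a non-singular variety, and the function $g$ and the vector field $\xi$ are regular at its centre. To see it, compute along $u$ the order of the wedge product of $dg$ with the differentials of all local coordinates but one.\vspace{0.3cm}

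{\bf 2.1. The lift of a test system.} Let $u=\ord_E$ be a divisorial valuation over $V$, and set $\mu=4A(u)$. Near the general point of its centre choose \'etale coordinates $(w,z_1,\dots,z_M)$ on $\PP$ with $V=\{w=0\}$. They identify $\PP$, \'etale locally along $V$, with $V\times{\mathbb C}$. A regular function has an expansion $g=\sum g_jw^j$, where the $g_j$ are functions on $V$. Set
$$
\wt u(g)=\min_{j\geqslant 0}\,(u(g_j)+j\mu).
$$
This is the divisorial valuation given by the blow up of $E\times\{0\}$ with weights $(1,\mu)$. The definition and (\ref{der}) give
\begin{equation}\label{lift}
\begin{gathered}
\wt u(f)=4A(u),\qquad A(\wt u)=5A(u),\\
\wt u(g)\leqslant u(g|_V),\qquad \wt u(\xi g)\geqslant\wt u(g)-4A(u)
\end{gathered}
\end{equation}
for every regular vector field $\xi$. We fix one such lift for each $u_i$ and set $\wt\nu=\sum c_i\wt u_i$.

{\bf Lemma 2.1.} {\it Every non-zero form $h$ on $\PP$ satisfies $\wt\nu(h)\leqslant\deg h$. The inequality is strict if $f$ divides $h$.}

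{\bf Proof.} Write $h=f^jh_0$ with $h_0|_V\neq 0$. Then $\wt\nu(f)=4\alpha<d$ and $\wt\nu(h_0)\leqslant\nu(h_0|_V)\leqslant\deg h_0$. Q.E.D.

By a {\it model} we mean a log resolution $\pi\colon Y\to\PP$ of $V$ on which every $\wt u_i$ is given by a divisor $\wt E_i$. These divisors are exceptional. The strict transform of $V$ is denoted by $W$.

Define a linear function on the classes of $\QQ$-divisors on $Y$ by
$$
\psi\Bigl(bH+\sum y_EE\Bigr)=b+\sum c_i\,y_{\wt E_i},
$$
where $E$ runs over the exceptional prime divisors. By Lemma 2.1, {\it $\psi$ is non-negative on effective divisors}.\vspace{0.3cm}

{\bf 2.2. Nearly extremal ideals.} For an ideal sheaf $\fs$ on $\PP$ we write $\fs_V=\fs\cdot\OO_V$.

{\bf Proposition 2.1.} {\it Let $\fs$ be generated by forms of degree $b$, with $\fs_V\neq 0$. Assume that
\begin{equation}\label{near}
b-\wt\nu(\fs)+4\alpha+1<d/4.
\end{equation}
Then $\wt u_i(\fs)=u_i(\fs_V)$ for all $i$.}

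{\bf Proof.} By (\ref{near}) there is a rational number $\beta\in(\frac14,1)$ such that
\begin{equation}\label{beta}
b-\wt\nu(\fs)+\beta(d-4\alpha)+5\alpha+1<d/2.
\end{equation}
We first show that adding $\beta V$ does not change the multiplier ideals of $\fs$.

{\bf Lemma 2.2.} {\it For every rational $\gamma\in(0,1)$ we have $\JJ(\fs^\gamma f^\beta)=\JJ(\fs^\gamma)$.}

{\bf Proof.} Take a model $Y$ that is also a log resolution of $\fs$, and write $\fs\OO_Y=\OO_Y(-Z_\fs)$. For $x\geqslant 0$ set
$$
\Theta_x=\gamma Z_\fs+x\pi^*V-K_{Y/\PP}.
$$
Suppose that a function $h$ on an open set $U\subset\PP$ lies in $\JJ(\fs^\gamma)$ but not in $\JJ(\fs^\gamma f^\beta)$. Let $\beta'\in(0,\beta]$ be the largest number such that
\begin{equation}\label{jump}
\ord_Eh\geqslant\ord_E\Theta_{\beta'}-1
\end{equation}
for all prime divisors $E\subset Y$ meeting $\pi^{-1}(U)$. The divisors for which equality holds are components of $\pi^*V$. They are exceptional, because $\beta'<1$ and $\fs_V\neq 0$.

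We perturb $\Theta_{\beta'}$ so that only one equality remains. Let $Q$ be a small effective exceptional $\QQ$-divisor with general coefficients, such that $-Q$ is $\pi$-ample. Let $\varepsilon$ be the maximum of $\ord_EQ/\ord_Ef$ over the divisors giving equality in (\ref{jump}). This maximum is attained for a unique divisor, which from now on is denoted by $E$. If we replace $\Theta_{\beta'}$ by
$$
\Theta=\Theta_{\beta'-\varepsilon}+Q,
$$
then (\ref{jump}) is an equality for $E$ and is strict for all other divisors. In particular, the coefficient of $E$ in $\Theta$ is an integer.

Let $k$ be the least integer greater than $\gamma b+\beta'd$, and set $D=kH-K_{Y/\PP}-\lfloor\Theta\rfloor$. Then
$$
D\sim_\QQ\Bigl[\gamma(bH-Z_\fs)+\bigl(k-\gamma b-(\beta'-\varepsilon)d\bigr)H-Q\Bigr]+\{\Theta\}.
$$
The class in square brackets is ample if $Q$ is small enough. The function $h$ defines a section of
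$$
K_Y+E+D\sim(k-M-2)H+E-\lfloor\Theta\rfloor
$$
over $\pi^{-1}(U)$, and this section does not vanish along $E$. By Proposition 1.2 the class $K_Y+E+D+k_0H$ is $\QQ$-effective.

Now we evaluate $\psi$ on this class. The non-exceptional part of $\lfloor\Theta\rfloor-E$ is effective, and the coefficient of $\wt E_i$ in $\lfloor\Theta\rfloor-E$ is at least
$$
\gamma\wt u_i(\fs)+4(\beta'-\varepsilon)A(u_i)-5A(u_i).
$$
Using $k\leqslant\gamma b+\beta'd+1$ and (\ref{k0}), we get
$$
0\leqslant\gamma(b-\wt\nu(\fs))+\beta'(d-4\alpha)+4\varepsilon\alpha+5\alpha+1-d/2.
$$
Since $b\geqslant\wt\nu(\fs)$, this contradicts (\ref{beta}) for small $\varepsilon$. Q.E.D. for the lemma.

Let $u=u_i$, and choose a local section $g$ of $\fs$ with $\wt u(g)=\wt u(\fs)$. By (\ref{der}), $\partial_wg\in\JJ(\fs^\gamma)$ for every $\gamma<1$. Applying Lemma 2.2 and letting $\gamma$ tend to $1$, we obtain
$$
\wt u(\partial_wg)+4A(u)\geqslant\wt u(\fs)+(4\beta-1)A(u)>\wt u(g).
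$$
The left hand side equals $\min_{j\geqslant 1}(u(g_j)+j\mu)$. So the minimum defining $\wt u(g)$ is attained at $j=0$, and $\wt u(\fs)=u(g|_V)\geqslant u(\fs_V)$. The opposite inequality follows from (\ref{lift}). Q.E.D. for the proposition.


\section{Lifting of extremal forms}

This section contains the proof of Theorem 3. Subsection 3.1 gives a standard lifting lemma, Subsection 3.2 the induction, and Subsection 3.3 the conclusion. We assume that $d>60\alpha+12$ and fix an extremal form $\sigma$ of degree $m\geqslant 1$.\vspace{0.3cm}

{\bf 3.1. Lifting with a bounded loss.}

{\bf Lemma 3.1.} {\it Let $\fd$ be an ideal sheaf on $\PP$ generated by forms of degree $b$, with $\fd_V\neq 0$, and let $k>b-r$. Then every form $g\in H^0(V,\JJ(\fd_V)(k))$ is the restriction of a form $\wt g$ on $\PP$ such that}
$$
\wt u_i(\wt g)\geqslant\wt u_i(\fd)-A(u_i)\quad\mbox{\it for all }i.
$$

{\bf Proof.} Take a model $Y$ that resolves $\fd$, and write $\fd\OO_Y=\OO_Y(-Z_\fd)$. The divisor $D=(k+r)H-Z_\fd$ is nef and big, so $H^1(Y,K_Y+D)=0$. The form $g$ is a section of $K_W+D|_W$. It therefore extends to a section of $K_Y+W+D$. Such a section is a form of degree $k$ whose order along $\wt E_i$ is greater than $\wt u_i(\fd)+\wt u_i(f)-A(\wt u_i)$. It remains to use (\ref{lift}). Q.E.D.\vspace{0.3cm}

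{\bf 3.2. The induction.} For an integer $t\geqslant 1$ set
$$
\fj_t=\JJ(\sigma^{t/m})\subset\OO_V.
$$
By Nadel vanishing, $H^j(V,\fj_t(k))=0$ for $j>0$ and $k>t-r$. So $\fj_t$, regarded as a sheaf on $\PP$, is $(t+d-1)$-regular.

It follows that $\fj_t(t+d-1)$ is globally generated. It also follows that
$$
{\cal M}_t=\bigoplus_{k\geqslant t+d-1}H^0(V,\fj_t(k))
$$
has a linear resolution over the homogeneous coordinate ring of $\PP$ \cite[Chapter 4]{Eis}. In particular, ${\cal M}_t$ is generated in degree $t+d-1$, and all relations among the generators are consequences of linear ones.

{\bf Proposition 3.1.} {\it For every $t\geqslant 1$ there is an ideal sheaf $\fs_t$ on $\PP$, generated by forms of degree $t$, such that:

{\rm (a)} every form in ${\cal M}_t$ is the restriction of a form on $\PP$ lying in $\fs_t$;

{\rm (b)} $\wt\nu(\fs_t)\geqslant t-6\alpha-1$.}

{\bf Proof.} For $t=1$ take $\fs_1=\OO_\PP$. Let $t\geqslant 2$, and assume that $\fs=\fs_{t-1}$ has been constructed. By (a) we have $\fj_t\subset\fj_{t-1}\subset\fs_V$.

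Let $\fd$ be generated by the partial derivatives of the generators of $\fs$. These are forms of degree $t-2$. The ideal $\fd$ contains $\fs$ and the first derivatives of all local sections of $\fs$. By (\ref{lift}),
\begin{equation}\label{d}
\wt u_i(\fd)\geqslant\wt u_i(\fs)-4A(u_i).
\end{equation}

{\bf Step 1: an intermediate ideal on $V$.} Set
$$
\fc=\JJ\bigl(\sigma^{t/2m}\,\fd_V^{1/2}\bigr)\subset\OO_V.
$$
We need the following four properties of this ideal.

(c1) {\it $\fc$ contains the sections of $\fj_t$ and their derivatives along vector fields on $V$.} Let $h$ be such a function, and $u$ any divisorial valuation over $V$. By (\ref{der}), $u(h)>\frac tmu(\sigma)-2A(u)$. Since $\fj_t\subset\fs_V$, we also have $u(h)\geqslant u(\fd_V)$. The average of these two inequalities is the condition defining $\fc$.

(c2) $\fc\subset\JJ(\fd_V)$. By subadditivity $\sigma^t$ lies in $\fj_t^m$. Hence $\frac tmu(\sigma)\geqslant u(\fj_t)\geqslant u(\fd_V)$ for all $u$, and the inclusion follows.

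(c3) $H^1(V,\fc(t-1))=0$. This is Nadel vanishing, since $t-1+r>\frac12t+\frac12(t-2)$.

(c4) $\nu(\fc)\geqslant t-6\alpha-1$. By (\ref{d}) and the induction hypothesis, $\nu(\fd_V)\geqslant\wt\nu(\fd)\geqslant t-10\alpha-2$. As $\sigma$ is extremal,
$$
\nu(\fc)\geqslant\tfrac12\bigl(t+\nu(\fd_V)\bigr)-\alpha\geqslant t-6\alpha-1.
$$
This is where the error is halved.

{\bf Step 2: correcting the normal derivative.} Let $\tau\in{\cal M}_t$ have degree $t+d-1$. By the induction hypothesis, $\tau=h|_V$ for a form $h$ lying in $\fs$.

In a local trivialization choose a vector field $\xi$ transversal to $V$, and consider the class of $(\xi h/\xi f)|_V$ modulo $\fc$. By (c1) this class does not depend on $\xi$, and the local classes glue to a section of $(\OO_V/\fc)(t-1)$. By (c3) that section comes from a form $g$ of degree $t-1$ on $V$.

The form $g$ lies in $\fd_V+\fc$, and so in $\JJ(\fd_V)$ by (c2). Let $\wt g$ be its lift given by Lemma 3.1, and set
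$$
\wt\tau=h-f\wt g.
$$
Then $\wt\tau|_V=\tau$, and {\it all first derivatives of $\wt\tau$, restricted to $V$, lie in $\fc$}. Moreover, (\ref{d}) and the equality $\wt u_i(f)=4A(u_i)$ give
\begin{equation}\label{tau}
\wt u_i(\wt\tau)\geqslant\wt u_i(\fs)-A(u_i).
\end{equation}

{\bf Step 3: linear syzygies.} Let $\tau_1,\dots,\tau_N$ be a basis of the part of ${\cal M}_t$ of degree $t+d-1$, with lifts $\wt\tau_j$ as in Step 2. Every relation $\sum\ell_j\tau_j=0$ on $V$ with linear coefficients gives an identity
\begin{equation}\label{syz}
\sum\ell_j\wt\tau_j=fq
\end{equation}
on $\PP$, where $q$ is a form of degree $t$. We define $\fs_t$ to be the ideal generated by all these forms $q$.

The relation $f\cdot\tau_j=0$ in ${\cal M}_t$ is a combination of linear relations. Taking the same combination of the identities (\ref{syz}) and dividing by $f$, we see that $\wt\tau_j$ lies in $\fs_t$. This proves (a). In particular, $(\fs_t)_V\neq 0$.

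By (\ref{tau}) and (\ref{syz}),
$$
\wt\nu(\fs_t)\geqslant\wt\nu(\fs)-5\alpha\geqslant t-11\alpha-2.
$$
This estimate is weaker than (b). However, $15\alpha+3<d/4$, so it allows us to apply Proposition 2.1, which gives $\wt\nu(\fs_t)=\nu((\fs_t)_V)$.

Finally, differentiate (\ref{syz}) in a direction transversal to $V$ and restrict to $V$. By Step 2 and (c1) we get $q|_V\in\fc$. So $(\fs_t)_V\subset\fc$, and (b) follows from (c4). Q.E.D.\vspace{0.3cm}

{\bf 3.3. End of the proof of Theorem 3.} Take $t=m$. The ideal $\fj_m$ is generated by $\sigma$, so $\sigma$ lies in $(\fs_m)_V\subset\JJ((\fs_m)_V)$. Lemma 3.1 with $b=k=m$ gives a lift $\wt\sigma$ such that $\wt\nu(\wt\sigma)\geqslant m-7\alpha-1$. The principal ideal $(\wt\sigma)$ therefore satisfies (\ref{near}). By Proposition 2.1, $\wt u_i(\wt\sigma)=u_i(\sigma)$ for all $i$. Q.E.D.


\section{Extension of fibrations}

Here we prove Theorem 1. In Subsection 4.1 we construct the map $\Lambda$, in Subsection 4.2 we describe its fibres, and in Subsection 4.3 we estimate $s=\dim S$.\vspace{0.3cm}

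{\bf 4.1. The test system of a fibration.} Embed a projective model of $S$ in a projective space. Then $\lambda$ is given by non-zero forms $\sigma_0,\dots,\sigma_N$ of some degree $m$ on $V$, with no common divisor. Let $\wt V\to V$ be a resolution of the ideal they generate, and let $F_0\subset\wt V$ be a general fibre.

Fix a small rational $\varepsilon>0$. The class $K_{F_0}$ is not big, so $K_{F_0}-\varepsilon H$ is not pseudoeffective. By \cite{BDPP} there is a curve $C$, moving in a family that covers $F_0$, such that
$$
K_{\wt V}\cdot C<\varepsilon H\cdot C.
$$
If $F_0$ is uniruled, we take $C$ with $K_{\wt V}\cdot C<0$. By semicontinuity, every effective class on $\wt V$ restricts to an effective class on $F_0$. So $C$ is non-negative on all effective divisors of $\wt V$.

Let $E_i$ be the exceptional prime divisors on $\wt V$ with $E_i\cdot C>0$. Set $u_i=\ord_{E_i}$ and $c_i=(E_i\cdot C)/(H\cdot C)$. Intersecting $C$ with strict transforms of divisors on $V$ shows that $\nu=\sum c_iu_i$ is a test system. Since $A(u_i)\geqslant 2$, we have
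\begin{equation}\label{rho}
\rho:=\sum c_i(A(u_i)-1)=r+\frac{K_{\wt V}\cdot C}{H\cdot C}<r+\varepsilon,\qquad\alpha\leqslant 2\rho.
\end{equation}
Thus $d>60\alpha+12$ when $\varepsilon$ is small, and Theorem 3 applies.

Set $l_i=\min_ju_i(\sigma_j)$. The curve $C$ is contracted by $\lambda$, so $\sum c_il_i=m$. It follows that every $\sigma_j$ is extremal, with $u_i(\sigma_j)=l_i$. Let $\wt\sigma_j$ be the lifts given by Theorem 3.

Let $P$ be a homogeneous polynomial of degree $k$ vanishing on $S$. The form $P(\wt\sigma_0,\dots,\wt\sigma_N)$ has degree $km$ and is divisible by $f$, and the value of $\wt\nu$ on it is at least $km$. By Lemma 2.1 it is zero. Therefore the forms $\wt\sigma_j$ define a map
$$
\Lambda\colon\PP\dashrightarrow S\quad\mbox{with}\quad\Lambda|_V=\lambda.
$$

Choose a model $\pi\colon Y\to\PP$ that resolves the ideal $(\wt\sigma_0,\dots,\wt\sigma_N)$. Let $L$ be the pull back to $Y$ of the hyperplane class of $S$. The divisor $W$ dominates the Stein factorization of $Y\to S$, and its general fibre over $S$ is irreducible. So $\Lambda$ is a fibration.

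From now on $G\subset Y$ is a very general fibre and $F=W\cap G$. Both are non-singular and irreducible. We denote their images in $\PP$ by $\overline G$ and $\overline F$.\vspace{0.3cm}

{\bf 4.2. The fibres of the extension.} By construction,
\begin{equation}\label{psi}
\psi(L)=0,\qquad\psi(W)=d-4\alpha,\qquad\psi(K_Y)=-(M+2)+\rho+4\alpha.
\end{equation}

{\bf Lemma 4.1.} {\it If $D$ is a $\QQ$-divisor on $Y$ with $\psi(D)<0$, then $D|_G$ is not pseudoeffective.}

{\bf Proof.} If $D|_G$ is pseudoeffective, then $D+xH$ is big over $S$ for every rational $x>0$. So $D+xH+kL$ is big for large $k$, which gives $\psi(D)+x\geqslant 0$. Q.E.D.

We have $\rho+4\alpha\leqslant 9\rho<9r+1$. By the lemma, $K_G+(M+1-9r)H$ is not pseudoeffective. Comparing this with (\ref{pl}), we obtain the preliminary bound $s\leqslant 9r$.

{\bf Lemma 4.2.} {\it The morphism $\pi$ contracts all components of the divisor $\pi^*V|_G$ other than $F$.}

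{\bf Proof.} Suppose not. Then there is an exceptional component $E$ of $\pi^*V$, dominating $S$, on which $H+L$ is big. The class $H+L$ is free and defines a birational morphism. So $E$ does not lie in the augmented base locus of $D=(k_0+1)H+kL$ for $k\geqslant 1$.

By Proposition 1.1 the class $K_E+(k_0+1)H$ is big over $S$. Hence $K_E+D|_E$ is big for large $k$. By Takayama's theorem, $K_Y+E+D$ is $\QQ$-effective. On the other hand, (\ref{k0}) gives
$$
\psi(K_Y+E+D)\leqslant-(M+2)+5\alpha+k_0+1\leqslant 5\alpha+1-d/2<0,
$$
a contradiction. Q.E.D.

Thus the intersection cycle of $\overline G$ and $V$ is $\overline F$. This completes the proof of Theorem 1 (i).\vspace{0.3cm}

{\bf 4.3. The dimension of the base.} We may assume that $s\geqslant r$. Set $c=s+3$ and define $\beta$ by
$$
(1-\beta)(d-4\alpha)=c+\varepsilon.
$$
Since $s\leqslant 9r$, we have $\beta\in(0,1)$. By (\ref{rho}) and (\ref{psi}),
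$$
\psi(K_Y+\beta W+cH)=\rho-r-\varepsilon<0.
$$
So $K_G+\beta F+cH$ is not pseudoeffective, and we are in the situation of Subsection 1.2.

The pair $(\PP,V)$ is canonical, so the class $K_G+F+rH$ is effective. If $\delta(F)=0$, this gives $\delta(K_G)\geqslant-r$, contrary to (\ref{mori}). Hence $\delta(F)>0$, that is, $F'$ is a divisor dominating $B$. The class $dH-F$ is effective, so $\delta(F)\leqslant d$. Now (\ref{mori}) gives
\begin{equation}\label{eta}
\delta(K_G+F)<(1-\beta)d-c.
\end{equation}

By adjunction \cite[Chapter 16]{Kol92}, the restriction of $K_{G'}+F'$ to the normalization of $F'$ is the canonical class plus an effective divisor. The subvariety $\overline F\subset V$ has codimension $s+1=c-2$ in $\PP$. So Lemma 1.3 (ii) applies with $e=1$:
$$
\delta(K_G+F)\geqslant d-2-(M-s)=s-r.
$$
Combine this with (\ref{eta}), use $4\alpha<8(r+\varepsilon)$, and let $\varepsilon$ tend to zero. We get
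$$
s-r\leqslant\frac{8r(s+3)}{d-8r},
$$
which is equivalent to the inequality in part (ii). The proof of Theorem 1 is complete.

Corollary 1 follows, since $S$ is dominated by $\PP$ and $d-16r>104r$.


\section{Fibrations with uniruled fibres}

It remains to prove Theorem 2. Its assumptions imply $d\geqslant 120r+13$ and $d>8r(r+5)$, so $s\leqslant r$ by Theorem 1. We assume that $s=r$ and derive a contradiction. In Subsection 5.1 we show that $\overline G$ is a linear subspace, and in Subsection 5.2 we exclude that case.

We keep the notation of \S 4. Now $\dim G=d-1$, and $\rho<r$ because the fibres are uniruled. We may choose $Y$ so that the Gauss map of $\overline G$ is regular on $G$.\vspace{0.3cm}

{\bf 5.1. The ambient fibres are linear.} This time set $c=r+5$, and define $\beta$ by $(1-\beta)(d-4\alpha)=c$. Then $\psi(K_Y+\beta W+cH)=\rho-r<0$. As in Subsection 4.3, we obtain a Mori fibre space with $\delta(F)>0$ and
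\begin{equation}\label{half}
\delta(K_G+F)<(1-\beta)d-c<\frac{8r(r+5)}{d-8r}\leqslant\frac12.
\end{equation}
Let ${\cal T}$, $\BB$, $\Gamma$ and $J$ be the objects of Subsection 1.1 for $\overline G$, and set $R=\pi^*V|_G-F$. By (\ref{pl}),
\begin{equation}\label{gam}
\Gamma+J\sim K_G+dH\sim K_G+F+R.
\end{equation}

{\bf Lemma 5.1.} {\it We have $\delta(\Gamma)<\frac12$.}

{\bf Proof.} By (\ref{half}) and (\ref{gam}), it is enough to show that $\ord_EJ\geqslant\ord_ER$ for every component $E$ of $R$ with $\delta(E)>0$.

Suppose first that the gradient of $f$ vanishes on ${\cal T}|_E$. Then the bundle $\BB|_E$, of rank $r\leqslant c-2$, surjects onto $\OO((d-1)H)$. Since $\Gamma$ is free, Lemma 1.3 (i) applies to $Z'=E'$ and $D=\Gamma$, and gives $\delta(\Gamma)\geqslant d-1$. But (\ref{gam}) and (\ref{mori}) give $\delta(\Gamma)\leqslant\delta(K_G)+d<d-c$. So this case does not occur.

Therefore, if $w$ is a local equation of $V$, the differential $dw$ is non-zero on the limit tangent space at a general point of $E$. We can then choose functions $z_2,\dots,z_{d-1}$ on $\PP$ such that $\ord_EJ$ is the order along $E$ of the form
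$$
\pi^*(dw\wedge dz_2\wedge\dots\wedge dz_{d-1}).
$$
This order is at least $\ord_Ew-1$. Equality is possible only if the $z_j$ are algebraically independent on $E$, and that is excluded by Lemma 4.2. So $\ord_EJ\geqslant\ord_Ew=\ord_ER$. Q.E.D.

{\bf Proposition 5.1.} {\it The variety $\overline G$ is a linear subspace.}

{\bf Proof.} Suppose that the Gauss map of $\overline G$ is not constant on $F$. Let $F_1$ be a component of the intersection of $F$ with a general divisor in $|\Gamma|$. Its transform $F'_1\subset G'$ is admissible of codimension $2$. Its image in $\PP$ lies in $V$ and has dimension $d-3$ and codimension $r+2=c-3$.

Applying adjunction twice, we see that Lemma 1.3 (ii) can be used with $D=K_G+F+\Gamma$. It gives $\delta(K_G+F+\Gamma)\geqslant 1$, which contradicts (\ref{half}) and Lemma 5.1.

So the Gauss map is constant on $F$, and $\overline F$ lies in a linear subspace of dimension $d-1$. This subspace is not contained in $V$, because $d-1>M/2$. Hence $\deg\overline F\leqslant d$. By Theorem 1 (i), $\deg\overline F=d\deg\overline G$, so $\deg\overline G=1$. Q.E.D.\vspace{0.3cm}

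{\bf 5.2. Exclusion of the linear case.} Write $\Pi=\overline G\cong\PP^{d-1}$. Then $\overline F=V\cap\Pi$ is a hypersurface of degree $d$ in $\Pi$. The $r$ partial derivatives of $f$ in directions transversal to $\Pi$ have no common zero on $\Sing\overline F$. Therefore $\dim\Sing\overline F\leqslant r-1$.

We will construct a divisor on $\Pi$ whose non-klt locus is too small for its degree. Comparing the canonical classes of $\PP$ and $\Pi$, we get
$$
K_{Y/\PP}|_G=K_{G/\Pi}+\pi^*D,
$$
where $D$ is an effective divisor of degree $r$ on $\Pi$ that does not contain $\overline F$.

Let $R_0$ be the part of $\pi^*V$ supported on the divisors $\wt E_i$. By (\ref{psi}),
$$
\psi(K_Y+dH-R_0)=\rho-r<0.
$$
By Lemma 4.1, the divisor $K_{G/\Pi}-R_0|_G$ is not effective. So for some $i$ there is a component $E$ of $\wt E_i\cap G$ whose log discrepancy $A_\Pi(E)$ over $\Pi$ satisfies
$$
A_\Pi(E)\leqslant 4A(u_i)=\ord_E\overline F.
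$$
For this divisor $\ord_ED=5A(u_i)-A_\Pi(E)\geqslant A(u_i)$. Consequently, for every rational $x\in(0,\frac1{4r})$ the pair $(\Pi,\Delta)$, where
$$
\Delta=(1-x)\overline F+4xD,
$$
is not klt. Let $Z\neq\emptyset$ be the subscheme defined by $\JJ(\Delta)$.

{\bf Lemma 5.2.} {\it We have $\dim Z\leqslant r$.}

{\bf Proof.} Since $\deg(4xD)<1$, the support of $Z$ lies in $\overline F$.

The multiplicity of $D|_{\overline F}\sim rH$ along a complete curve disjoint from $\Sing\overline F$ is at most $r$ \cite[Chapter 2]{Pukh13}. Since $\dim\Sing\overline F\leqslant r-1$, the non-singular points of $\overline F$ at which this multiplicity exceeds $r$ form a set of dimension at most $r$.

At every other non-singular point of $\overline F$ the pair $(\overline F,4xD|_{\overline F})$ is klt. By inversion of adjunction \cite[Chapter 17]{Kol92}, the pair $(\Pi,\Delta)$ is klt at such a point. Q.E.D.

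By Nadel vanishing, $\chi(\OO_Z(k))=0$ for all integers $k$ with $\deg\Delta-d<k<0$. The Hilbert polynomial of $Z$ is non-zero and has degree $\dim Z$. Therefore
$$
r\geqslant\dim Z\geqslant d-1-\deg\Delta>xd-2.
$$
Letting $x$ tend to $\frac1{4r}$, we get $d\leqslant 4r(r+2)$, contrary to our assumption. This completes the proof of Theorem 2.


\end{document}
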